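\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\shd}{\mathcal{D}}
\newcommand{\she}{\mathcal{E}}
\newcommand{\shg}{\mathcal{G}}
\newcommand{\shh}{\mathcal{H}}
\newcommand{\shk}{\mathcal{K}}
\newcommand{\shm}{\mathcal{M}}
\newcommand{\shn}{\mathcal{N}}
\newcommand{\sho}{\mathcal{O}}
\newcommand{\shs}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Av}{Av}
\let\leq\leqslant
\let\geq\geqslant

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
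\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Semilinearity of spherical multiplicities]{Families of monodromic $\shd$-modules and semilinearity of spherical multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the multiplicities of Harish-Chandra modules with respect to a reductive spherical subgroup depend on the parameters. We prove that, for irreducible modules, standard modules and principal series, and in every $\Ext$ degree, they are determined by finitely many conditions of the form ``a rational affine function of the parameter is a natural number''. Hence multiplicities can only jump along rational affine subspaces, sporadic parameters have bounded denominators, and multiplicities are periodic under translations which do not cross a finite set of hyperplanes.
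\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction.}
Let $G$ be a connected complex reductive group and let $X$ be its flag variety. Let $K$ and $H$ be reductive subgroups of $G$, not necessarily connected, which are spherical, that is, have finitely many orbits on $X$. We fix a reductive subgroup $L$ of $K\cap H$ and a finite dimensional algebraic $H$-module $F$. Lie algebras are denoted by gothic letters, and $\N=\{0,1,2,\dots\}$. The multiplicities of a $(\fg,K)$-module $\pi$ are the numbers
\[
m^i(\pi)=\dim\Ext^i_{(\fh,L)}(\pi,F),\qquad i\geq 0.
\]
In the main case $K$ and $L$ are the complexified maximal compact subgroups of real forms of $G$ and $H$. Then $m^0$ counts equivariant linear maps on a Harish-Chandra module. This setting includes the symmetric spaces and the branching problems for the pairs $(GL_{n+1},GL_n)$ and $(SO_{n+1},SO_n)$.

The size of these numbers is well understood. For smooth representations and $i=0$, Kobayashi and Oshima \cite{KO} related sphericity to uniform boundedness. Finiteness and boundedness in higher degrees were studied with $\shd$-modules by Kitagawa \cite{Kit} and Li \cite{Li}. Much less is known about their variation. For the pair $(O(n+1,1),O(n,1))$, Kobayashi and Speh \cite{KS1} found that the space of symmetry breaking operators between spherical principal series with parameters $a,b\in\C$ has dimension one, except when
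\[
-b\in\N\quad\text{and}\quad (b-a)/2\in\N,
\]
where it has dimension two. More recently they asked how multiplicities change when the infinitesimal character is translated. For general linear and unitary groups they proved a stability theorem inside regions bounded by hyperplanes, which they call fences \cite{KS2}. For general real spherical spaces there is a rationality theorem for the infinitesimal characters of the discrete series \cite{KKOS}. For $p$-adic groups, semicontinuity in families is studied in \cite{AS} and \cite{CF}.

These results leave two questions for an arbitrary spherical pair. Do the multiplicities jump only along rational affine subspaces of the space of continuous parameters? Is their behaviour under translation always governed by finitely many fences? As far as we know, neither had been answered in general. Note that $m^i$ is computed by an infinite linear system depending polynomially on the parameter, so one could expect it to degenerate along arbitrary algebraic subvarieties. Note also that the translation principle does not apply directly, since tensoring $\pi$ with a finite dimensional module changes $F$.

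We answer both questions affirmatively for the multiplicities $m^i$. The Beilinson--Bernstein construction arranges the irreducible modules, the standard modules and the principal series into finitely many families $\pi(\nu,\mu)$, where $\nu$ is a continuous parameter and $\mu$ is an integral weight. In Theorem~\ref{T:main} we prove that there are finitely many affine forms $\varphi_1,\dots,\varphi_r$ with rational coefficients such that all the numbers $m^i(\pi(\nu,\mu))$ depend only on the set
\[
\{\,l\mid \varphi_l(\nu,\mu)\in\N\,\}.
\]
In other words, they depend only on which of the factors $\Gamma(-\varphi_l)$ have a pole. No regularity, integrality or unitarity is assumed. The two answers are deduced in Theorem~\ref{T:loci}.

The proof passes from $K$-equivariant to $H$-equivariant $\shd$-modules by the geometric form of the Zuckerman functors (\cite{MP}, \cite{Kc}, \cite{Kit}). The multiplicity becomes a sum of products of two factors. The first factor is topological, and we control it by the theorem of Budur and Wang \cite{BW} on absolute sets, which develops an idea of Simpson \cite{Si}. The second is the multiplicity of $F$ in a standard $(\fg,H)$-module. For symmetric $H$ it is given by Blattner's formula, but for general $H$ the sum in that formula can be infinite. Propositions~\ref{P:indep} and~\ref{P:blattner} provide what is needed in its place.

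The result has two limits. We do not compute the forms $\varphi_l$, so for the groups they treat \cite{KS1} and \cite{KS2} are more precise. Also, our statements concern Harish-Chandra modules. They give statements on smooth representations when automatic continuity is available, as it is for symmetric spaces (Corollary~\ref{C:sym}).

\section{Semilinear functions, Hilbert functions and absolute sets}

Let $E$ be a finite dimensional complex vector space with a $\Q$-structure.

\begin{definition}\label{D:semi}
A subset of $E$ is \emph{semilinear} if it belongs to the Boolean algebra generated by the sets $\{\varphi\in\N\}$, where $\varphi$ runs over the affine forms defined over $\Q$. A function on a semilinear set is \emph{semilinear} if it takes finitely many values and its level sets are semilinear.
\end{definition}

The sets $\{\varphi\in\Z\}$ and $\{\varphi=0\}$ are semilinear, being the union and the intersection of $\{\varphi\in\N\}$ and $\{-\varphi\in\N\}$. So is any lattice of rational vectors. Semilinear functions are stable under sums, products, composition with affine maps defined over $\Q$, and gluing along finite semilinear coverings.

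The semilinear subsets of a lattice $\Lambda$ are the Boolean combinations of linear inequalities and congruences. By the theorems of Presburger and Ginsburg--Spanier \cite{GS}, they are exactly the finite unions of sets
\begin{equation}\label{E:linear}
\gamma+\N v_1+\dots+\N v_s,\qquad \gamma,v_1,\dots,v_s\in\Lambda.
\end{equation}
We call a function on $\Lambda$ \emph{piecewise polynomial} if $\Lambda$ has a finite semilinear partition on each part of which the function agrees with a polynomial. Such functions are stable under sums and integral affine substitutions.

\begin{lemma}\label{L:bounded}
A bounded piecewise polynomial function is semilinear.
\end{lemma}
\begin{proof}
We can cover $\Lambda$ by finitely many sets \eqref{E:linear} on each of which the function is polynomial. A polynomial which is bounded on $\N^s$ is constant.
\end{proof}

\begin{lemma}\label{L:hilbert}
Let $R$ be a finitely generated commutative $\C$-algebra graded by $\Lambda$. Let $P$ be a finitely generated graded $R$-module whose components $P_\kappa$ are finite dimensional. Then $\kappa\mapsto\dim P_\kappa$ is piecewise polynomial.
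\end{lemma}
\begin{proof}
We may assume that $R$ is a polynomial ring in homogeneous variables $x_1,\dots,x_n$. Passing to an initial module does not change the dimensions, so we may assume that $P$ is a direct sum of shifted quotients of $R$ by monomial ideals. As a graded vector space $P$ is then a finite direct sum of shifts of rings $\C[x_l\mid l\in J]$ (a Stanley decomposition, cf.~\cite{SW}). Each of these rings has finite dimensional components, so its Hilbert function is a vector partition function. By \cite{St}, such a function is quasi-polynomial on each of finitely many rational polyhedral cones covering its support.
\end{proof}

From now on varieties and $\shd$-modules are algebraic. Let $A$ be a torus with character lattice $\Lambda_A$, so that $\fa^*=\Lambda_A\otimes\C$. We view $\nu\in\fa^*$ as an invariant $1$-form and set $\shk_\nu=(\sho_A,d+\nu)$. This is a regular connection, and $\nu\mapsto\shk_\nu$ identifies the torus $\fa^*/\Lambda_A$ with the space of rank one local systems on $A$.

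\begin{definition}\label{D:geom}
A family $(\shm_\nu)_{\nu\in\fa^*}$ of regular holonomic modules on a smooth variety is \emph{geometric} if $\shm_\nu$ is obtained from $\shk_\nu$ by a finite sequence, independent of $\nu$, of the following operations: the functors $f_+,f_!,f^+,f^!$ for morphisms $f$ of smooth varieties, shifts, duality, tensor products, intermediate extensions and the cohomology functors $\shh^k$.
\end{definition}

Budur and Wang proved that the sets of local systems defined by means of these operations are absolute constructible, and they determined such sets in rank one. Through the Riemann--Hilbert correspondence their result reads as follows.

\begin{theorem}[\cite{BW}]\label{T:BW}
Let $(E_\nu)$ be a geometric family on a point. Then $\nu\mapsto\dim E_\nu$ takes finitely many values, and each of its level sets in $\fa^*/\Lambda_A$ is a finite Boolean combination of torsion translates of subtori.
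\end{theorem}

The inverse image in $\fa^*$ of a torsion translate of a subtorus is defined by finitely many conditions $\varphi\in\Z$, with $\varphi$ rational affine. Hence $\nu\mapsto\dim E_\nu$ is semilinear.

\section{Monodromic $\shd$-modules on $G/N$}

Let $B=TN$ be a Borel subgroup of $G$, let $\Lambda$ be the character lattice of $T$, and let $W$ be the Weyl group. The positive roots are those of $N$, their half sum is $\rho$, and $w\cdot\lambda=w(\lambda+\rho)-\rho$. We call $\lambda\in\ft^*$ \emph{dominant} if $\langle\lambda+\rho,\alpha^\vee\rangle$ is not a negative integer for any positive root $\alpha$. This condition is semilinear, and every orbit of the dot action contains a dominant element.

We set $Y=G/N$ and denote by $p:Y\to X$ the projection, which is a right $T$-torsor. For $\mu\in\Lambda$, let $\sho(\mu)\subset p_*\sho_Y$ be the sheaf of functions $u$ with $u(yt)=\mu(t)u(y)$.

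A $\shd_Y$-module $\shn$ is \emph{$\lambda$-monodromic} if $\ft$ acts semisimply on $p_*\shn$ with weights in $\lambda+\Lambda$. We denote by $\shn^{(\lambda)}$ the subsheaf of weight $\lambda$. The functor $\shn\mapsto\shn^{(\lambda)}$ is an equivalence onto the quasi-coherent modules over the sheaf $\shd_\lambda$ of twisted differential operators on $X$, and $\shn^{(\lambda+\mu)}=\shn^{(\lambda)}\otimes\sho(\mu)$. We set $\Gamma_\lambda(\shn)=\Gamma(X,\shn^{(\lambda)})$.

For $w\in W$ let $R_w$ be the intertwining functor with proper supports. Up to a shift it is $p_{1!}\,p_2^+$, where $p_1$ and $p_2$ are the projections of a $G$-orbit in $Y\times Y$ lying over the pairs of flags in relative position $w$. The following facts are due to Beilinson and Bernstein (\cite{BB1}, \cite{BB2}; see also \cite{Mi} and \cite{Ya}).

\begin{theorem}\label{T:BB}
Let $\lambda\in\ft^*$.
\begin{enumerate}
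\item If $\lambda$ is dominant, quasi-coherent $\shd_\lambda$-modules have no higher cohomology.
\item Let $\shn$ be holonomic and $\lambda$-monodromic. Then the modules $\shh^kR_w\shn$ are $w\lambda$-monodromic. If $w\cdot\lambda$ is dominant, there are natural isomorphisms of $\fg$-modules
\[
H^k(X,\shn^{(\lambda)})\simeq\Gamma_{w\cdot\lambda}(\shh^kR_w\shn).
\]
\end{enumerate}
\end{theorem}

The construction in (2) is $G$-equivariant. Hence the isomorphism respects the action of any subgroup of $G$ for which $\shn$ is equivariant.

Let $Q=KyT$ be an orbit of $K\times T$ in $Y$, and let $j:Q\to Y$ be the inclusion. There are finitely many such orbits. The morphism $j$ is affine, because the $B$-orbits in $G/K$ are affine varieties. Set
\[
S=\{t\in T\mid yt\in Ky\},\qquad A=T/S,\qquad f:Q\to A,\quad f(kyt)=tS.
\]
Then $\Lambda_A\subset\Lambda$, $\fa^*\subset\ft^*$, and the fibres of $f$ are the $K$-orbits in $Q$. For $\nu\in\fa^*$ the connection $\she_\nu=f^*\shk_\nu$ is $K$-equivariant and $\nu$-monodromic.

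\begin{lemma}\label{L:orbit}
Every $K$-equivariant $\lambda$-monodromic holonomic module $\she$ on $Q$ is a direct sum of modules $\she_\nu$ with $\nu\in\fa^*\cap(\lambda+\Lambda)$. The equivariant modules $\she_\nu$ and $\she_{\nu'}$ are isomorphic if and only if $\nu-\nu'\in\Lambda_A$.
\end{lemma}
\begin{proof}
Since $K\times T$ acts transitively, $\she$ is a connection. The stabilizers of $K$ in $Y$ are unipotent, hence connected. They act trivially on the fibres of $\she$, since their Lie algebras do. By descent, $f^*$ is therefore an equivalence from connections on $A$ to $K$-equivariant connections on $Q$. A connection on $A$ on whose sections $\fa$ acts semisimply is a direct sum of connections $\shk_\nu$.
\end{proof}

\begin{definition}\label{D:families}
We set $\shm^+_\nu=j_+\she_\nu$, $\shm^!_\nu=j_!\she_\nu$ and $\shm^{!+}_\nu=j_{!+}\she_\nu$. For $\star\in\{+,!,!+\}$, $k\geq0$ and $(\nu,\mu)\in\fa^*\times\Lambda$, we define the $(\fg,K)$-module
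\[
\pi_Q^{\star,k}(\nu,\mu)=H^k\bigl(X,(\shm^\star_\nu)^{(\nu+\mu)}\bigr).
\]
\end{definition}

\begin{remark}\label{R:families}
By \cite{BB1}, every irreducible $(\fg,K)$-module is of the form $\pi_Q^{!+,0}(\nu,\mu)$ with $\nu+\mu$ dominant. Suppose that $K$ comes from a real form of $G$. Then the modules $\pi_Q^{+,0}$ and $\pi_Q^{!,0}$ with dominant parameter give the standard modules. If $Q$ is the open orbit, the modules $\pi_Q^{+,0}(\nu,\mu)$ include all the principal series induced from a minimal parabolic subgroup, and $\nu$ is their continuous parameter up to a rational shift (cf.~\cite{HMSW}).
\end{remark}

Let $Z$ be a smooth $K$-stable locally closed subset of a $G$-variety. The $K$-equivariant $\shd$-modules on $Z$ correspond to the $G$-equivariant $\shd$-modules on $G\times^KZ$. We call a family of $K$-equivariant modules on $Z$ \emph{geometric} if the corresponding family on $G\times^KZ$ is geometric, and we use the same convention for $H$ and $L$. Since $G$ is connected, forgetting the $G$-equivariance is a fully faithful functor on modules. Thus this convention keeps track of the action of the component groups.

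The families $\shm^\star_\nu$ are geometric, since $f$ extends to a $G$-invariant morphism $G\times^KQ\to A$. So are the families $\shh^kR_w\shm^\star_\nu$, since $G\times^KY=G/K\times Y$ and $R_w$ acts on the second factor.

\section{Euler characteristics of $H$-equivariant $\shd$-modules}

Let $\Sigma\subset T^*X$ be the zero set of the moment map of $H$. It is the union of the conormal bundles of the finitely many $H$-orbits, hence it is Lagrangian. Let $V\subset\fg^*$ be its image under the moment map $T^*X\to\fg^*$ of $G$. This map is proper, so $V$ is a closed $H$-stable cone.

\begin{lemma}\label{L:finite}
A finitely generated $H$-equivariant $\sho(\fg^*)$-module supported on $V$ has finite $H$-multiplicities.
\end{lemma}
\begin{proof}
We may assume that it is a module over $\sho(V)$. Its isotypic components are then finitely generated over $\sho(V)^H$, so it suffices to prove that $\sho(V)^H=\C$.

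Since $H$ is reductive, a homogeneous invariant of positive degree on $V$ lifts to a homogeneous $H$-invariant polynomial on $\fg^*$. Let $u$ be the pull-back of this polynomial to $T^*X$. It Poisson commutes with the components of the moment map of $H$, so its Hamiltonian vector field is tangent to $\Sigma$. As $\Sigma$ is Lagrangian, $u$ is locally constant on the smooth part of $\Sigma$. Being homogeneous of positive degree, $u$ vanishes on $\Sigma$.
\end{proof}

Let $\shn$ be an $H$-equivariant $\lambda$-monodromic holonomic module on $Y$. We set
\[
\chi(\shn,\lambda)=\sum_k(-1)^k\dim\Hom_H\bigl(F,H^k(X,\shn^{(\lambda)})\bigr).
\]
Choose an $H$-stable good filtration of $\shn^{(\lambda)}$. Its graded module is a coherent sheaf $\shg$ on $T^*X$, supported on $\Sigma$, and Lemma~\ref{L:finite} applies to $H^k(T^*X,\shg)$. Hence the $F$-isotypic part of the spectral sequence of the filtration has a finite dimensional first page. It follows that $\chi(\shn,\lambda)$ is well defined, that it is additive in $\shn$, and that
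\begin{equation}\label{E:gr}
\chi(\shn,\lambda+\mu)=\sum_k(-1)^k\dim\Hom_H\bigl(F,H^k(T^*X,\shg\otimes\sho(\mu))\bigr)
\end{equation}
for every $\mu\in\Lambda$.

We now use the constructions of the previous section with $H$ in place of $K$. For an orbit $O$ of $H\times T$ in $Y$ they give an affine embedding $j_O:O\to Y$, a torus $A_O$ with character lattice $\Lambda_O\subset\Lambda$, a morphism $f_O:O\to A_O$, and connections $\she_{O,\eta}$ for $\eta\in\fa_O^*$. We set $\shs_{O,\eta}=j_{O+}\she_{O,\eta}$.

The next statement is an equivariant variant of the fact that the characteristic cycle of $\shs_{O,\eta}$ does not depend on $\eta$ (cf.~\cite{Gi}).

\begin{proposition}\label{P:indep}
For $\mu\in\Lambda$, the integer
\[
\beta_O(\mu)=\chi(\shs_{O,\eta},\eta+\mu)
\]
does not depend on $\eta\in\fa_O^*$.
\end{proposition}
\begin{proof}
By equivariant resolution of singularities, there are a smooth projective $H$-variety $Z$ and an $H$-morphism $Z\to X$ with the following property: $Z$ contains $p(O)$ as a dense open subset whose complement is a normal crossing divisor. Let $q:\tilde Z=Z\times_XY\to Y$ be the projection and let $D=\tilde Z\smallsetminus O$.

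The connection $\she_{O,\eta}$ is $(\sho_O,d+\omega_\eta)$ with $\omega_\eta=f_O^*\eta$. This form is $H\times T$-invariant. It is a linear combination of logarithmic differentials of units on $O$, so it has logarithmic poles along $D$. We let $H\times T$ act on $\she_{O,\eta}$ through its natural action on $\sho_O$. Then $\shs_{O,\eta}^{(\eta+\mu)}$ is the part of $p_*\shs_{O,\eta}$ on which $T$ acts by $\mu$.

For $n\geq0$ consider the logarithmic de Rham complex of right $q^{-1}\shd_Y$-modules
\[
C^\bullet_{n,\eta}=\Omega^\bullet_{\tilde Z}(\log D)(nD)\otimes q^*\shd_Y,
\]
whose differential is twisted by $\omega_\eta$. For $n$ large enough, depending on $\eta$, the same complex with $\shd_{\tilde Z}$ in place of $q^*\shd_Y$ is a resolution of the right module associated with $(\sho_{\tilde Z}(*D),d+\omega_\eta)$. Indeed, in local coordinates this reduces to the one variable isomorphism $\shd/\shd(x\partial_x-a)\simeq\sho[x^{-1}]x^a$, which holds for $a\notin\N$. For such $n$ we obtain
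\[
Rq_*C^\bullet_{n,\eta}[\dim\tilde Z]\simeq\omega_Y\otimes\shs_{O,\eta}.
\]
The bundle $\omega_Y$ is trivialized by a $G$-invariant form, on which $T$ acts by a character $\delta$. Therefore $(-1)^{\dim\tilde Z}\chi(\shs_{O,\eta},\eta+\mu)$ is the alternating sum of the multiplicities of $F\boxtimes(\mu+\delta)$ in the hypercohomology of $C^\bullet_{n,\eta}$.

We filter $C^\bullet_{n,\eta}$ by taking, as the $l$-th step in degree $k$, the operators of order at most $l+k$. This filtration is exhaustive, bounded below and $H\times T$-stable. The term $\omega_\eta\wedge$ disappears in the graded complex, which is thus \emph{independent of $\eta$}. It is the Koszul complex on $\tilde Z\times_YT^*Y$ of the tautological section of $\Omega^1_{\tilde Z}(\log D)$, tensored with $\sho(nD)$.

The vector fields of $\fh\oplus\ft$ are tangent to $D$. Hence the tautological section can only vanish at covectors which annihilate them. The quotient $(\tilde Z\times_YT^*Y)/T$ is proper over $\fg^*$, and we have just seen that the support of the Koszul cohomology maps into $V$. By Lemma~\ref{L:finite}, $F\boxtimes(\mu+\delta)$ has finite multiplicity in the hypercohomology of the graded complex. So the alternating sum can be computed on the graded complex. To compare two values of $\eta$, it now suffices to choose an $n$ which is large enough for both.
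\end{proof}

\begin{proposition}\label{P:blattner}
The function $\beta_O:\Lambda\to\Z$ is semilinear.
\end{proposition}
\begin{proof}
We compute $\beta_O$ with $\eta=0$ and check the two hypotheses of Lemma~\ref{L:bounded}.

\subsubsection*{Step 1} The function $\beta_O$ is bounded.

For $\lambda\in\ft^*$ set $\mathcal P_\lambda=\shd_\lambda\otimes_{U(\fh)}F$. For the filtration by order, its graded module is a quotient of $(\sho_{T^*X}/\fh\,\sho_{T^*X})\otimes F$. This sheaf is independent of $\lambda$ and is supported on $\Sigma$. Hence $\mathcal P_\lambda$ is holonomic, and its length is bounded by a constant $c$ independent of $\lambda$. For any $H$-equivariant $\lambda$-monodromic holonomic $\shn$ we get
\[
\dim\Hom_H(F,\Gamma_\lambda(\shn))\leq\dim\Hom_{\shd_\lambda}(\mathcal P_\lambda,\shn^{(\lambda)})\leq c\cdot\mathrm{length}(\shn).
\]
Given $\mu$, choose $w$ such that $w\cdot\mu$ is dominant. Theorem~\ref{T:BB}(2) gives
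\[
|\beta_O(\mu)|\leq c\sum_k\mathrm{length}(\shh^kR_w\shs_{O,0}),
\]
and the right hand side depends only on $w$.

\subsubsection*{Step 2} The function $\beta_O$ is piecewise polynomial.

It is given by \eqref{E:gr} for a fixed sheaf $\shg$. To study the right hand side of that formula we may replace $G$ by a finite covering and $H$ by its inverse image, which only enlarges $\Lambda$. So we assume that the derived group of $G$ is simply connected.

Let $\mathcal R$ be the Grothendieck group of finitely generated $H$-equivariant $\sho(\fg^*)$-modules supported on $V$. It is generated by classes of $\sho(V)$-modules, and it is a module over the representation ring $R(G)$. The map
\[
\Psi:K^G(X)\to\mathcal R,\qquad a\mapsto[R\Gamma(T^*X,\shg\otimes a)],
\]
is $R(G)$-linear, and $\beta_O(\mu)$ is the multiplicity of $F$ in $\Psi(\sho(\mu))$.

By \cite[Proposition 1.6]{KL}, $K^G(X)$ is a free $R(G)$-module of finite rank on which the pairing $(a,b)\mapsto[R\Gamma(X,a\otimes b)]$ is perfect. If $(a_l)$ and $(b_l)$ are dual bases, then
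\[
\Psi(\sho(\mu))=\sum_l[R\Gamma(X,b_l\otimes\sho(\mu))]\cdot\Psi(a_l).
\]
Each $b_l$ is an integral combination of line bundles $\sho(\gamma)$, and the Borel--Weil--Bott theorem gives
\[
[R\Gamma(X,\sho(\kappa))]=\sum_{w\in W}(-1)^{\ell(w)}[\Gamma(X,\sho(w\cdot\kappa))].
\]
Thus $\beta_O$ is a finite integral combination of functions $\mu\mapsto h_M(w\cdot(\mu+\gamma))$. Here $M$ is a finitely generated $H$-equivariant $\sho(V)$-module and
\[
h_M(\kappa)=\dim\Hom_H\bigl(F,M\otimes\Gamma(X,\sho(\kappa))\bigr),
\]
which is finite by Lemma~\ref{L:finite}.

Now $h_M$ is the Hilbert function of the $\Lambda$-graded module $\Hom_H(F,M\otimes\sho(Y))$ over the algebra $(\sho(V)\otimes\sho(Y))^H$. Both are finitely generated, because $\sho(Y)$ is a finitely generated algebra and $H$ is reductive. We conclude by Lemma~\ref{L:hilbert}.
\end{proof}

We can now treat an arbitrary geometric family.

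\begin{theorem}\label{T:euler}
Let $A$ be a torus and let $\iota:\fa^*\to\ft^*$ be a linear map defined over $\Q$. Let $(\shn_\nu)_{\nu\in\fa^*}$ be a geometric family of $H$-equivariant modules on $Y$ such that $\shn_\nu$ is $\iota\nu$-monodromic. Then the function
\[
(\nu,\mu)\mapsto\chi(\shn_\nu,\iota\nu+\mu)
\]
is semilinear on $\fa^*\times\Lambda$.
\end{theorem}
\begin{proof}
For an orbit $O$ and $(\nu,\eta)\in\fa^*\times\fa_O^*$ set
\[
c_O(\nu,\eta)=\sum_k(-1)^k\dim\Hom(\she_{O,\eta},\shh^kj_O^!\shn_\nu),
\]
where the morphisms are $H$-equivariant and $j_O^!$ is the right adjoint of $j_{O!}$. On $G\times^HO$ such morphisms are simply morphisms of connections. So each $\Hom$ is the space of flat sections of a tensor product of two geometric families, one depending on $\nu$ and the other on $-\eta$. These spaces form a geometric family on a point for the torus $A\times A_O$. By Theorem~\ref{T:BW}, $c_O$ is semilinear.

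In the Grothendieck group of $H$-equivariant $\iota\nu$-monodromic holonomic modules, the local cohomology triangles of the decomposition of $Y$ into orbits give
\[
[\shn_\nu]=\sum_{O,k}(-1)^k[j_{O+}\shh^kj_O^!\shn_\nu].
\]
Applying Lemma~\ref{L:orbit} and Proposition~\ref{P:indep}, we obtain
\begin{equation}\label{E:formula}
\chi(\shn_\nu,\iota\nu+\mu)=\sum_O\sum_\eta c_O(\nu,\eta)\,\beta_O(\iota\nu+\mu-\eta),
\end{equation}
where $\eta$ runs over representatives of $\fa_O^*\cap(\iota\nu+\Lambda)$ modulo $\Lambda_O$.

It remains to choose these representatives as affine functions of $\nu$. Fix $O$. The lattice $\Lambda'=\Lambda\cap\fa_O^*$ contains $\Lambda_O$ with finite index, and it has a complement $\Lambda''$ in $\Lambda$. Write $\iota=\iota'+\iota''$ according to the decomposition $\ft^*=\fa_O^*\oplus(\Lambda''\otimes\C)$. The set $\fa_O^*\cap(\iota\nu+\Lambda)$ is empty unless $\iota''\nu\in\Lambda''$, and then it equals $\iota'\nu+\Lambda'$.

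So the contribution of $O$ to \eqref{E:formula} vanishes outside the semilinear set $\{\iota''\nu\in\Lambda''\}$. On this set it equals
\[
\sum_\gamma c_O(\nu,\iota'\nu+\gamma)\,\beta_O(\iota''\nu+\mu-\gamma),
\]
where $\gamma$ runs over a fixed set of representatives of $\Lambda'/\Lambda_O$. By Proposition~\ref{P:blattner} this is a finite sum of products of semilinear functions.
\end{proof}

\section{Semilinearity of the multiplicities}

\subsection{Reminder on the averaging functors}
Let $\shm$ be an $L$-equivariant $\lambda$-monodromic holonomic module on $Y$. The module $\sho_H\boxtimes\shm$ descends to a module $\tilde\shm$ on $H\times^LY$. Let $a:H\times^LY\to Y$ be the action map and let $d=\dim H/L$. We set
\[
\Av^i\shm=\shh^{i-d}a_+\tilde\shm.
\]
These modules are holonomic, $H$-equivariant and $\lambda$-monodromic.

The functors $\Av^i$ send geometric families of $K$-equivariant modules to geometric families of $H$-equivariant modules. Indeed, after induction to $G$ they are given by the inverse and direct images along
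\[
G/K\times Y\longleftarrow G/L\times Y\longrightarrow G/H\times Y.
\]
They localize the derived Zuckerman functors (cf.~\cite{MP}, \cite{Kc}, \cite{Kit}). We recall the proof of the form of this fact which we use.

\begin{lemma}\label{L:zuck}
If $\lambda$ is dominant, then
\[
\dim H^i\bigl(\fh,L;F^*\otimes\Gamma_\lambda(\shm)\bigr)=\chi(\Av^i\shm,\lambda).
\]
\end{lemma}
\begin{proof}
The isomorphism $[h,y]\mapsto(hL,hy)$ identifies $a$ with the projection of $H/L\times Y$ onto $Y$. The variety $H/L$ is affine, since $L$ is reductive. Hence $\Av^i\shm$ is the $i$-th cohomology of the direct image of the relative de Rham complex of $\tilde\shm$. This direct image is a complex of $\lambda$-monodromic $\shd_Y$-modules, so by Theorem~\ref{T:BB}(1) its cohomology commutes with $\Gamma_\lambda$.

The fibres of the action map $H\times Y\to Y$ are the orbits of the action $g\cdot(h,y)=(hg^{-1},gy)$ of $H$. So the complex obtained by applying $\Gamma_\lambda$ is the relative Chevalley--Eilenberg complex
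\[
\Hom_L\bigl({\textstyle\bigwedge^\bullet}(\fh/\fl),\sho(H)\otimes\Gamma_\lambda(\shm)\bigr).
\]
Here $(\fh,L)$ acts on $\sho(H)$ by right translations, and the equivariant structure is the action of $H$ by left translations. The functor $\Hom_H(F,\cdot)$ is exact and sends $\sho(H)$ to $F^*$. Therefore
\[
\Hom_H(F,\Gamma_\lambda(\Av^i\shm))\simeq H^i\bigl(\fh,L;F^*\otimes\Gamma_\lambda(\shm)\bigr).
\]
By Theorem~\ref{T:BB}(1) again, the left hand side has dimension $\chi(\Av^i\shm,\lambda)$.
\end{proof}

\subsection{Main results and proofs}
We fix an orbit $Q$ of $K\times T$ in $Y$, with its torus $A$. By \emph{the multiplicities at $(\nu,\mu)$} we mean the collection of the numbers $m^i(\pi_Q^{\star,k}(\nu,\mu))$, for all $i$, $k$ and $\star$.

\begin{theorem}\label{T:main}
The multiplicities are finite, and there are affine forms $\varphi_1,\dots,\varphi_r$ on $\fa^*\times\ft^*$, defined over $\Q$, such that the multiplicities at $(\nu,\mu)\in\fa^*\times\Lambda$ depend only on the set $\{\,l\mid\varphi_l(\nu,\mu)\in\N\,\}$.
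\end{theorem}

\begin{theorem}\label{T:loci}
There are an integer $e\geq1$, a finite set $\mathcal V$ of rational linear subspaces of $\fa^*$ and a subgroup $\Lambda_0$ of finite index in $\Lambda$ with the following properties.
\begin{enumerate}
\item For any $i,k,\star,\mu$ and $n$, the closure of the jump locus
\[
J=\{\nu\in\fa^*\mid m^i(\pi_Q^{\star,k}(\nu,\mu))\geq n\}
\]
in the usual topology is a locally finite union of rational affine subspaces with directions in $\mathcal V$. The isolated points of $J$ belong to $\frac1e\Lambda_A$.
\item For any $(\nu,\mu)$ there is $\nu'\in\Lambda_A\otimes\Q$ such that the multiplicities at $(\nu,\mu)$ and $(\nu',\mu)$ coincide.
\item Let $\gamma\in\Lambda_0$. Assume that, whenever $\varphi_l(\nu,\mu)$ is an integer, $\varphi_l(\nu,\mu)$ and $\varphi_l(\nu,\mu+\gamma)$ lie on the same side of $-\frac12$. Then the multiplicities at $(\nu,\mu)$ and $(\nu,\mu+\gamma)$ coincide.
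\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The multiplicities vanish for $i>d$ or $k>\dim X$. So it suffices to prove that each of them is a semilinear function. We fix $\star$ and $k$, and write $\pi(\nu,\mu)$ for $\pi_Q^{\star,k}(\nu,\mu)$.

\subsubsection*{Step 1} We show that the functions
\[
h^i_L(\nu,\mu)=\dim H^i(\fh,L;F^*\otimes\pi(\nu,\mu))
\]
are finite and semilinear. For $w\in W$ let $U_w$ be the set of pairs $(\nu,\mu)$ such that $w\cdot(\nu+\mu)=w\nu+w\cdot\mu$ is dominant. These sets are semilinear and cover $\fa^*\times\Lambda$. On $U_w$, Theorem~\ref{T:BB}(2) gives an isomorphism of $(\fg,K)$-modules
\[
\pi(\nu,\mu)\simeq\Gamma_{w\nu+w\cdot\mu}(\shh^kR_w\shm^\star_\nu).
\]
By Lemma~\ref{L:zuck} we have, on $U_w$,
\[
h^i_L(\nu,\mu)=\chi(\Av^i\shh^kR_w\shm^\star_\nu,\;w\nu+w\cdot\mu).
\]
The modules $\Av^i\shh^kR_w\shm^\star_\nu$ form a geometric family of $H$-equivariant $w\nu$-monodromic modules. The map $\mu\mapsto w\cdot\mu$ is an affine bijection of $\Lambda$. Hence Theorem~\ref{T:euler}, with $\iota\nu=w\nu$, shows that $h^i_L$ is semilinear on $U_w$. Since there are finitely many $w$, it is semilinear.

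\subsubsection*{Step 2} We pass to the $\Ext$ groups. Let $\varepsilon$ be the character by which $L$ acts on $\bigwedge^d(\fh/\fl)$, viewed as an $(\fh,L)$-module with trivial action of $\fh$. As $H$ and $L$ are reductive, $\varepsilon^2=1$. By Poincar\'e duality for relative Lie algebra cohomology (\cite[Chapter III]{KV}), for any $(\fh,L)$-module $\pi$ we have
\[
\Ext^i_{(\fh,L)}(\pi,F)\simeq H_i(\fh,L;F^*\otimes\pi)^*\simeq H^{d-i}(\fh,L;F^*\otimes\pi\otimes\varepsilon)^*.
\]
If $\varepsilon$ is trivial, then $m^i(\pi(\nu,\mu))=h^{d-i}_L(\nu,\mu)$.

Otherwise let $L'$ be the kernel of $\varepsilon$, a reductive subgroup of index two. Decomposing the $(\fh,L')$-cohomology under $L/L'$, we find
\[
m^i(\pi(\nu,\mu))=h^{d-i}_{L'}(\nu,\mu)-h^{d-i}_L(\nu,\mu).
\]
Step 1 applies to $L'$ as well as to $L$, so the function is semilinear in both cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:loci}]
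Fix $\mu$. Consider the hyperplanes $\{\nu\mid\varphi_l(\nu,\mu)=s\}$, where $s\in\Z$ and $\varphi_l$ is not constant in $\nu$. They form a locally finite arrangement defined over $\Q$. The directions of its flats, including $\fa^*$ itself, belong to a finite set $\mathcal V$ independent of $\mu$. For a flat $P$ let $P^\circ$ be the complement in $P$ of the smaller flats. It is open and dense in $P$, and by Theorem~\ref{T:main} the multiplicities are constant on it.

Thus $J$ is a union of sets $P^\circ$, and its closure is the union of the corresponding flats. An isolated point of $J$ is a flat of dimension zero. It therefore solves a square linear system whose matrix belongs to a finite set of rational matrices, and whose right hand side has denominators bounded independently of $\mu$. Cramer's rule gives the integer $e$. This proves (1).

For (2), let $P$ be the flat with $\nu\in P^\circ$. The real points of $P^\circ$ form a nonempty open subset of the real points of $P$, so $P^\circ$ contains a rational point.

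For (3), let $\Lambda_0$ be the group of all $\gamma\in\Lambda$ such that $\varphi_l(0,\gamma)-\varphi_l(0,0)\in\Z$ for every $l$. Translation by $\gamma$ preserves each condition $\varphi_l\in\Z$. Under the assumption of (3) it also preserves each condition $\varphi_l\in\N$, and Theorem~\ref{T:main} applies.
\end{proof}

\begin{corollary}\label{C:branch}
Let $G'_\R\subset G_\R$ be the groups of real points of connected reductive groups $G'\subset G$ defined over $\R$, with compatible complexified maximal compact subgroups $K'\subset K$. Assume that the diagonal subgroup $G'$ of $G\times G'$ is spherical. Let $\pi$ and $\pi'$ run over families as in Definition~\ref{D:families}, for $(\fg,K)$ and $(\fg',K')$ respectively, and let $\pi'^{\vee}$ be the contragredient of $\pi'$. Then
\[
\dim\Ext^i_{(\fg',K')}(\pi,\pi'^{\vee})
\]
is a semilinear function of the parameters of $\pi$ and $\pi'$ taken together.
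\end{corollary}
\begin{proof}
We have $\Ext^i_{(\fg',K')}(\pi,\pi'^\vee)\simeq\Ext^i_{(\fg',K')}(\pi\otimes\pi',\C)$. We repeat the proof of Theorem~\ref{T:main} for the group $G\times G'$, with the subgroups $K\times K'$, $G'$ and $K'$. On each set $U_w\times U_{w'}$, the module $\pi\boxtimes\pi'$ is the space of sections, at a dominant weight, of the exterior product of two geometric families. This product is again geometric, which is all that Step 1 requires.
\end{proof}

\begin{corollary}\label{C:sym}
Let $G_\R$ be the group of real points of a real form of $G$, and let $H_\R$ be an open subgroup of the fixed points of an algebraic involution $\sigma$ of $G_\R$. Then Theorems~\ref{T:main} and~\ref{T:loci} hold for the dimension of the space of continuous $H_\R$-invariant linear forms on the Casselman--Wallach globalization of $\pi_Q^{\star,k}(\nu,\mu)$.
\end{corollary}
\begin{proof}
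Choose a $\sigma$-stable maximal compact subgroup $K_\R$. Let $H=G^\sigma$, and let $L$ be the complexification of $K_\R\cap H_\R$. By the theorem of van den Ban and Delorme \cite{BD}, every $(\fh,L)$-invariant linear form on a Harish-Chandra module extends to a continuous $H_\R$-invariant form on its smooth globalization. So the dimension in question is $m^0$ for $F=\C$.
\end{proof}

The hypothesis that $H$ is spherical cannot be dropped.

\begin{example}
Let $H$ be connected and reductive but not spherical, and take $F=\C$. If $Q$ is the open orbit, then $\shm^{!+}_0=\sho_Y$. So $\pi_Q^{!+,0}(0,\mu)=\Gamma(X,\sho(\mu))$, and $m^0$ is the dimension of the $H$-invariants in this finite dimensional module. By \cite{VK}, some $\sho(\mu)$ has two independent invariant sections $u$ and $v$. The sections $u^sv^{n-s}$ of $\sho(n\mu)$, for $0\leq s\leq n$, are then invariant and independent. Thus $m^0$ is unbounded, and it is not semilinear. Among connected reductive subgroups, the conclusion of Theorem~\ref{T:main} therefore characterizes the spherical ones.
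\end{example}

\end{document}
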